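\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Qco}{\mathfrak{Qco}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\rest}{{\restriction}}

\begin{document}

\title[Completeness of cotorsion pairs]
{Completeness of cotorsion pairs and the strength of Salce's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Salce asked in 1979 whether every cotorsion pair is complete. Completeness is
what makes a cotorsion pair yield approximations and model structures, and it
is usually obtained by restricting the size of the generating modules. We prove
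that under the Weak Vop\v enka Principle no restriction is needed: every
cotorsion pair over every ring is complete. In fact, this principle is
equivalent to the assertion that every class of morphisms in a locally
presentable category generates a weak factorization system. For abelian groups,
the setting of the original question, we determine the exact consistency
strength of the positive answer: it is that of the assertion that the class of
all ordinals is subtle.
\end{abstract}

\maketitle

\section{Introduction}
By the work of Hovey \cite{H}, model structures on complexes of modules, or of
quasi--coherent sheaves, can be built from cotorsion pairs, provided that these
pairs are complete. The standard source of completeness is the theorem of Eklof
and Trlifaj \cite{ET2}, which applies to the pairs generated by a set. Many
natural classes do not come from a set. For instance, over a non--perfect ring
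there is no set of flat Mittag--Leffler modules that filters all the others
\cite{HT}. This is why Drinfeld vector bundles were replaced by their
$\kappa$--restricted versions in \cite{EGPT}. Estrada, Guil Asensio and Trlifaj
\cite{EGT} then proved that the restricted notion is local.

Behind such restrictions lies a problem posed by Salce \cite{S} when he
introduced cotorsion pairs of abelian groups: is \emph{every} cotorsion pair
complete? Eklof and Trlifaj \cite{ET1} proved that under V = L, the answer is
positive for the pairs cogenerated by a set over a hereditary ring. Eklof and
Shelah \cite{ES} obtained by forcing a model in which the pair cogenerated by
$\Z$ is not complete. Cox \cite{C} showed that if Vop\v enka's Principle is
consistent, then so is the positive answer for all hereditary rings (see also
\cite[\S6]{CPT}). His proof combines Vop\v enka's Principle with diamond
principles in order to find a generating set, and it needs the left--hand class
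to be closed under suitable submodules.

This leaves three questions. What happens over arbitrary rings? Do large
cardinals alone imply a positive answer? And are they needed at all? Our main
result answers the first two. It uses the Weak Vop\v enka Principle (WVP) of
\cite{ART}, whose consistency follows from that of one Woodin cardinal
\cite{W2}.

\begin{theorem}\label{main} Assume WVP. Then every cotorsion pair of modules
over any ring is complete. More generally, if $(\mathcal A,\mathcal B)$ is a
cotorsion pair in a Grothendieck category and $\mathcal A$ contains a
generator, then $(\mathcal A,\mathcal B)$ is complete.
\end{theorem}

We do not look for a generating set. Instead, we run the dual of the small
object argument through all the ordinals. The resulting tower need not become
constant, but we show that one of its terms is a retract of all the later ones,
and this suffices. The argument is not additive, and in its natural generality
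the hypothesis is optimal:

\begin{theorem}\label{wfs} WVP holds, if and only if for each locally
presentable category $\mathcal K$ and each class $\mathcal I$ of morphisms of
$\mathcal K$, the pair $({}^\square(\mathcal I^\square),\mathcal I^\square)$ is
a weak factorization system.
\end{theorem}

As for the third question, large cardinals are needed already for abelian
groups, and in that case we can say exactly how much is needed. The relevant
notion is subtlety, which is weak enough to be compatible with V = L.

\begin{theorem}\label{strength}
\begin{enumerate}
\item If V = L and $\Ord$ is subtle, then every cotorsion pair over a right
hereditary ring is generated by a set, and hence complete.
\item If every cotorsion pair of abelian groups is complete, then $\Ord$ is
subtle, or there exists a subtle cardinal.
\end{enumerate}
Consequently, the positive answer to Salce's problem for abelian groups is
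equiconsistent with the assertion that $\Ord$ is subtle.
\end{theorem}

Part (2) is proved by a direct construction which uses neither forcing nor
prediction principles. For arbitrary rings, our results place the consistency
strength of the positive answer between those of ``$\Ord$ is subtle'' and WVP.
We do not determine it exactly.

\section{Preliminaries}
Since we quantify over classes, we work in G\"odel--Bernays set theory with
global choice (GBC), a conservative extension of ZFC. Modules are right
modules.

For a class $\mathcal C$ in a Grothendieck category, we let
$\mathcal C^\perp=\{N\mid \Ext^1(\mathcal C,N)=0\}$ and
${}^\perp\mathcal C=\{M\mid \Ext^1(M,\mathcal C)=0\}$. A \emph{cotorsion pair}
is a pair $(\mathcal A,\mathcal B)$ with $\mathcal A={}^\perp\mathcal B$ and
$\mathcal B=\mathcal A^\perp$. It is \emph{generated} by $\mathcal C$ if
$\mathcal B=\mathcal C^\perp$, and \emph{cogenerated} by $\mathcal C$ if
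$\mathcal A={}^\perp\mathcal C$. It is \emph{complete} if each object $M$ fits
in exact sequences
$$0\to B\to A\to M\to 0\qquad\text{and}\qquad 0\to M\to B'\to A'\to 0$$
with $A,A'\in\mathcal A$ and $B,B'\in\mathcal B$. The map $A\to M$ is then
called a \emph{special $\mathcal A$--precover}. It is an
\emph{$\mathcal A$--precover}, that is, each morphism from an object of
$\mathcal A$ to $M$ factors through it.

A module is \emph{$\mathcal C$--filtered} if it is the union of a continuous
well--ordered chain of submodules starting at $0$ whose consecutive factors are
isomorphic to elements of $\mathcal C$. A class $\mathcal C$ is \emph{closed
under transfinite extensions} if it contains all $\mathcal C$--filtered
modules. We will use the following standard facts, see
\cite[3.1.2, 3.2.1 and 3.2.4]{GT}.

\begin{lemma}\label{et} Each class of modules of the form ${}^\perp\mathcal C$
is closed under transfinite extensions. If $\mathcal S$ is a set of
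$R$--modules, then the cotorsion pair generated by $\mathcal S$ is complete. If
moreover $R\in\mathcal S$, then ${}^\perp(\mathcal S^\perp)$ consists of the
direct summands of $\mathcal S$--filtered modules.
\end{lemma}

For locally presentable categories, we refer to \cite{AR}. They include all
Grothendieck categories and all categories of relational structures. We only
need three of their properties. If $\mathcal K$ is locally presentable, then it
has all small limits; it admits a fully faithful limit--preserving functor to
the category of presheaves of sets on a small category; and for each
$A\in\mathcal K$, the category $A/\mathcal K$ of objects under $A$ is locally
presentable \cite[1.28, 1.46 and 1.57]{AR}.

A \emph{tower} is an inverse system
$(X_\alpha,\ \pi_{\beta\alpha}:X_\beta\to X_\alpha\mid\alpha\le\beta)$, indexed
by an ordinal or by $\Ord$, such that
$X_\beta=\varprojlim_{\alpha<\beta}X_\alpha$ for each limit index $\beta$.

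For morphisms $l$ and $r$, we write $l\mathbin\square r$ if for all $u,v$ with
$ru=vl$ there exists $d$ with $dl=u$ and $rd=v$. The classes
$\mathcal I^\square$ and ${}^\square\mathcal I$ are defined accordingly. A
\emph{lifting pair} is a pair $(\mathcal L,\mathcal R)$ with
$\mathcal L={}^\square\mathcal R$ and $\mathcal R=\mathcal L^\square$; these
are exactly the pairs of the form
$({}^\square(\mathcal I^\square),\mathcal I^\square)$. A lifting pair is a
\emph{weak factorization system} if each morphism can be written as $rl$ with
$l\in\mathcal L$ and $r\in\mathcal R$. In any lifting pair, $\mathcal L$ is
closed under pushouts, and $\mathcal R$ is closed under products and pullbacks.
Moreover, if all the maps $\pi_{\alpha+1,\alpha}$ of a tower are in
$\mathcal R$, then so are all the $\pi_{\beta 0}$.

The link to cotorsion pairs is well known (cf.\ \cite{H}):

\begin{lemma}\label{link} Let $(\mathcal A,\mathcal B)$ be a cotorsion pair in
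a Grothendieck category, and $\mathcal E$ be the class of all epimorphisms with
kernel in $\mathcal B$. Let $\mathcal L={}^\square\mathcal E$ and
$\mathcal R=\mathcal L^\square$.
\begin{enumerate}
\item $\mathcal L$ is the class of all monomorphisms with cokernel in
$\mathcal A$.
\item Each $r\in\mathcal R$ has kernel in $\mathcal B$. If $\mathcal A$
contains a generator, then $r$ is an epimorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $l:U\to W$ be a monomorphism with cokernel $A\in\mathcal A$, let
$e:E\to D$ be an epimorphism with kernel $B\in\mathcal B$, and let $eu=vl$. The
pullback $E'=E\times_DW$ is an extension of $W$ by $B$, and $(u,l)$ embeds $U$
into $E'$. Since $E'/U$ is an extension of $A$ by $B$, there is a retraction
$E'\to B$ vanishing on $U$. Its kernel contains $U$ and maps isomorphically
onto $W$, which gives the required map $W\to E$.

Conversely, let $l:U\to W$ be in $\mathcal L$, with cokernel $A$. If $I$ is an
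injective object containing $U$, then $I\to0$ is in $\mathcal E$. So the
inclusion $U\to I$ factors through $l$, and $l$ is monic. The pushout $0\to A$
of $l$ is in $\mathcal L$, so each extension of $A$ by an object of
$\mathcal B$ splits.

(2) If $K$ is the kernel of $r$, then $K\to0$ is in $\mathcal R$. By (1), each
monomorphism $K\to E$ with cokernel in $\mathcal A$ splits, so
$K\in\mathcal B$. If $G\in\mathcal A$ is a generator, then
$(0\to G)\mathbin\square r$, so $r$ is an epimorphism.
\end{proof}

Finally, we recall the set--theoretic notions. A \emph{graph} is a set with a
binary relation. The \emph{Weak Vop\v enka Principle} says that there is no
sequence of graphs $(\Gamma_\alpha\mid\alpha\in\Ord)$ with exactly one
homomorphism $\Gamma_\beta\to\Gamma_\alpha$ for $\beta\ge\alpha$, and none for
$\beta<\alpha$.

Let $T$ be a class. A cardinal $\kappa$ is \emph{$T$--strong} if for each
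ordinal $\lambda$ there is an elementary embedding $j:V\to V'$ into a
transitive class, with critical point $\kappa$, such that $j(\kappa)>\lambda$,
$V_\lambda\subseteq V'$, and $j(T)\cap V_\lambda=T\cap V_\lambda$. Here
$j(T)=\bigcup_\alpha j(T\cap V_\alpha)$. Recall that a critical point $\kappa$
is inaccessible, and that $j$ is the identity on $V_\kappa$. We will use WVP
only through the following theorem of Wilson \cite{W2}.

\begin{theorem}\label{wilson} WVP holds, if and only if for each class $T$
there exists a $T$--strong cardinal.
\end{theorem}

Let $\theta$ be a regular uncountable cardinal, or $\Ord$. Following Jensen and
Kunen, we call $\theta$ \emph{subtle} if for each closed unbounded
$C\subseteq\theta$ and each sequence of sets $A_\beta\subseteq\beta$
($\beta\in C$), there exist $\gamma<\beta$ in $C$ such that
$A_\gamma=A_\beta\cap\gamma$. Subtle cardinals are inaccessible.

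\section{Splitting of towers}
Our key lemma extends to inverse limits an argument used for products of
structures by Wilson \cite{W1}, \cite{W2} and by Bagaria and Wilson \cite{BW}:
one applies an elementary embedding, and then evaluates at a new coordinate.

\begin{lemma}\label{tower} Assume WVP. Let $(X_\alpha,\pi_{\beta\alpha})$ be a
tower indexed by $\Ord$ in a locally presentable category. Then there is a
cardinal $\kappa$ such that $\pi_{\beta\kappa}$ is a split epimorphism for each
$\beta\ge\kappa$.
\end{lemma}
\begin{proof}
Applying a fully faithful limit--preserving functor, we can assume that the
$X_\alpha$ are presheaves of sets on a small category $\mathcal D$. Let
$T_\alpha$ be the pair consisting of $\mathcal D$ and the part of the tower
with indices $\le\alpha$. Let $T$ be the class function
$\alpha\mapsto T_\alpha$. By Theorem \ref{wilson}, there is a $T$--strong
cardinal $\kappa$.

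Given $\beta\ge\kappa$, choose $\lambda>\beta$ with
$T\rest(\beta+1)\in V_\lambda$, and let $j:V\to V'$ be a corresponding
embedding. Then $j(T)$ is a function which agrees with $T$ at all
$\alpha\le\beta$. For $\alpha<\kappa$, we get
$j(T_\alpha)=j(T)(\alpha)=T_\alpha\in V_{j(\kappa)}$, so $T_\alpha\in V_\kappa$
by elementarity. Thus $j$ fixes $\mathcal D$, its objects and morphisms, and
all the elements of the presheaves $X_\alpha$ with $\alpha<\kappa$.

By elementarity, $j(T_\kappa)$ gives an inverse system
$(X'_\alpha,\pi'_{\gamma\alpha}\mid\alpha\le\gamma\le j(\kappa))$ of presheaves
on $\mathcal D$, with $X'_{j(\kappa)}=j(X_\kappa)$. Its part with indices
$\le\beta$ is given by $j(T)(\beta)=T_\beta$, so it coincides with the original
tower. Since $j$ fixes the objects and morphisms of $\mathcal D$, the
assignment $x\mapsto j(x)$ is a morphism of presheaves
$X_\kappa\to X'_{j(\kappa)}$. Define a morphism $s:X_\kappa\to X_\beta$ by
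$$s(x)=\pi'_{j(\kappa),\beta}(j(x)).$$
For each $\alpha<\kappa$, we have
\begin{equation}\label{section}
\pi_{\beta\alpha}(s(x))=\pi'_{j(\kappa),\alpha}(j(x))
=j(\pi_{\kappa\alpha}(x))=\pi_{\kappa\alpha}(x).
\end{equation}
Since $X_\kappa=\varprojlim_{\alpha<\kappa}X_\alpha$, it follows that
$\pi_{\beta\kappa}s$ is the identity of $X_\kappa$.
\end{proof}

\begin{theorem}\label{factor} Assume WVP. Then each lifting pair
$(\mathcal L,\mathcal R)$ in a locally presentable category $\mathcal K$ is a
weak factorization system.
\end{theorem}
\begin{proof}
Write $\mathcal R$ as the union of an increasing sequence of sets
$(\mathcal R_\alpha\mid\alpha\in\Ord)$. Given $f:A\to Y$, we construct a tower
$(f_\alpha:A\to X_\alpha)$ in $A/\mathcal K$. We start from $f_0=f$, and take
inverse limits at limit ordinals. These limits are computed in $\mathcal K$.

If $f_\alpha$ is constructed, let $(r_i,u_i,v_i)$, $i\in I$, be all the triples
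such that $r_i:E_i\to D_i$ is in $\mathcal R_\alpha$, $u_i:A\to E_i$,
$v_i:X_\alpha\to D_i$, and $r_iu_i=v_if_\alpha$. We let
$$X_{\alpha+1}=X_\alpha\times_{\prod_{i\in I}D_i}\prod_{i\in I}E_i
\qquad\text{and}\qquad f_{\alpha+1}=(f_\alpha,(u_i)_{i\in I}).$$
The projection $\pi_{\alpha+1,\alpha}$ is a pullback of $\prod_{i\in I}r_i$, so
it is in $\mathcal R$.

Let $\kappa$ be provided by Lemma \ref{tower} for the category $A/\mathcal K$.
Then $f=\pi_{\kappa0}f_\kappa$ and $\pi_{\kappa0}\in\mathcal R$. It remains to
prove that $f_\kappa\in\mathcal L$.

Let $r:E\to D$ be in $\mathcal R$ and $ru=vf_\kappa$. Take $\alpha\ge\kappa$
with $r\in\mathcal R_\alpha$. The triple $(r,u,v\pi_{\alpha\kappa})$ occurs at
step $\alpha$, and the corresponding projection $d:X_{\alpha+1}\to E$ satisfies
$df_{\alpha+1}=u$ and $rd=v\pi_{\alpha+1,\kappa}$. Let $s$ be a section of
$\pi_{\alpha+1,\kappa}$ in $A/\mathcal K$, so $sf_\kappa=f_{\alpha+1}$. Then
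$(ds)f_\kappa=u$ and $r(ds)=v$.
\end{proof}

We can now prove the first two theorems of the Introduction.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{factor}, the lifting pair from Lemma \ref{link} is a weak
factorization system. By that lemma, the factorizations of $0\to M$ and
$M\to0$ give the two exact sequences required for $M$. In the case of
$R$--modules, $\mathcal A$ always contains the generator $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wfs}]
One implication is Theorem \ref{factor}. For the other, it suffices to find an
injectivity class which is not weakly reflective. Such examples go back to
Ad\'amek and Rosick\'y \cite{AR2}; we include a short construction.

Let $(\Gamma_\alpha\mid\alpha\in\Ord)$ be a counterexample to WVP, and
$\mathcal K$ be the category of sets with two binary relations. We view
$\Gamma_\alpha$ as an object of $\mathcal K$ whose second relation is
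$\Gamma_\alpha\times\Gamma_\alpha$. Let $\lambda_\alpha$ be a cardinal greater
than the number of maps $\Gamma_\alpha\to\alpha$, and let
$U_\alpha=\Gamma_\alpha\times\lambda_\alpha$. For each of the two relations, we
relate $(x,i)$ to $(y,i')$ in $U_\alpha$, iff $x$ is related to $y$ and
$i\ne i'$. Let $W_\beta$ be the disjoint union of $\Gamma_\beta$ and all the
$U_\alpha$ with $\alpha<\beta$. There is a morphism $U_\alpha\to W_\beta$ for
all $\alpha$ and $\beta$: for $\alpha\ge\beta$, use
$U_\alpha\to\Gamma_\alpha\to\Gamma_\beta$. So if
$\mathcal I=\{\emptyset\to U_\alpha\mid\alpha\in\Ord\}$ and $1$ is the terminal
object, then each $W_\beta\to1$ is in $\mathcal I^\square$.

Suppose that $\emptyset\to Y\to1$ is a factorization for the pair
$({}^\square(\mathcal I^\square),\mathcal I^\square)$, and let $\alpha\ge|Y|$.
Then there are morphisms $h:U_\alpha\to Y$ and $Y\to W_{\alpha+1}$. By the
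choice of $\lambda_\alpha$, we have $h(-,i)=h(-,i')$ for some $i\ne i'$, and
this map is a morphism $\Gamma_\alpha\to Y$. The composition
$\Gamma_\alpha\to W_{\alpha+1}$ has its image in $\Gamma_{\alpha+1}$, because
the second relation is reflexive on $\Gamma_\alpha$ and irreflexive on each
$U_\gamma$. But there is no homomorphism $\Gamma_\alpha\to\Gamma_{\alpha+1}$.
\end{proof}

\begin{example} Assume WVP.

(i) For each scheme $X$, the category $\Qco(X)$ and its category of complexes
are Grothendieck. So in either category, each class containing a generator
generates a complete cotorsion pair. This applies to the class of all Drinfeld
vector bundles, with no restriction on their size, whenever they generate
$\Qco(X)$.

(ii) In particular, the flat Mittag--Leffler modules generate a complete
cotorsion pair over any ring. If the ring is not right perfect, then the
left--hand class of this pair is strictly larger, since the flat
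Mittag--Leffler modules do not provide for precovers \cite{Sa}.
\end{example}

For pairs cogenerated by a set, much less than WVP is needed. A cardinal
$\kappa$ is \emph{$(\kappa+2)$--strong} if it is the critical point of an
elementary embedding $j:V\to V'$ with $V_{\kappa+2}\subseteq V'$.

\begin{theorem}\label{local} Let $\kappa$ be a $(\kappa+2)$--strong cardinal,
$R$ be a ring, and $M$, $N$ be $R$--modules, all three of cardinality
$<\kappa$. Then $M$ has a special ${}^\perp N$--precover.
\end{theorem}
\begin{proof}
We can assume that $R,M,N\in V_\kappa$. Define a tower
$(X_\alpha\mid\alpha\le\kappa)$ as follows. Let $X_0=M$. Let $X_{\alpha+1}$ be
the fibre product over $X_\alpha$ of a representative set of all extensions of
$X_\alpha$ by $N$. At limit ordinals, take the set of all compatible sequences.
Since $\kappa$ is inaccessible, we can choose $X_\alpha\in V_\kappa$ for all
$\alpha<\kappa$. Then $X_\kappa\subseteq V_{\kappa+1}$. Each
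$\pi_{\alpha+1,\alpha}$ is onto, and its kernel is a power of $N$. By Lemma
\ref{link}, $\pi_{\kappa0}$ is onto and has kernel in $({}^\perp N)^\perp$.

Let $(X'_\alpha,\pi'_{\gamma\alpha})$ be the image of this tower under $j$. It
agrees with the original tower below $\kappa$, and $X'_\kappa=X_\kappa$ because
$V_{\kappa+1}\subseteq V'$. The computation \eqref{section} shows that
$x\mapsto\pi'_{j(\kappa),\kappa+1}(j(x))$ is an $R$--linear section of
$\pi'_{\kappa+1,\kappa}$.

Any extension of $X_\kappa$ by $N$ can be realized on the set
$X_\kappa\times N$, so it is coded by a subset of $V_{\kappa+1}$ and belongs to
$V'$. By elementarity, its pullback along $\pi'_{\kappa+1,\kappa}$ splits.
Since this map has a section, the extension itself splits. Thus
$X_\kappa\in{}^\perp N$.
\end{proof}

For example, one such cardinal implies that $\Q$ has a special precover by a
Whitehead group. This is the property that fails in the model of \cite{ES}.

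\section{Cotorsion pairs over hereditary rings}
In this section we prove Theorem \ref{strength}(1). As in \cite{C}, we combine
reflection with the following theorem of Eklof and Trlifaj \cite{ET1} (see also
\cite[10.1.5]{GT}). The new point is that witnesses of cardinality exactly
$\kappa$ suffice, and subtlety can handle these.

\begin{theorem}\label{diamond} Assume V = L. Let $R$ be a right hereditary
ring, $N$ be a module, and $\kappa\ge|R|+|N|+\aleph_0$. Then each module in
${}^\perp N$ is filtered by modules from ${}^\perp N$ of cardinality
$\le\kappa$.
\end{theorem}

We also need the Hill Lemma (\cite[4.2.6]{GT}, \cite[Lemma 4.1]{EGT}), in the
following form. Let $\kappa\ge|R|+\aleph_0$, and let $M$ be filtered by a class
$\mathcal C$ of modules of cardinality $\le\kappa$. Then there is a family
$\mathcal H$ of submodules of $M$ such that
\begin{itemize}
\item[(a)] $\mathcal H$ contains $0$ and is closed under arbitrary sums,
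\item[(b)] $H'/H$ is $\mathcal C$--filtered for all $H\subseteq H'$ in
$\mathcal H$, and
\item[(c)] if $H\in\mathcal H$, $H\subseteq G\subseteq M$ and
$|G/H|\le\kappa$, then $G\subseteq H'$ for some $H'\in\mathcal H$ with
$|H'/H|\le\kappa$.
\end{itemize}
It has the following known consequence, cf.\ \cite{St}.

\begin{lemma}\label{intersect} Assume V = L. Let $R$ be right hereditary,
$\kappa\ge|R|+\aleph_0$, and $\mathcal N$ be a non--empty set of at most
$\kappa$ modules, each of cardinality $\le\kappa$. Then each
$M\in{}^\perp\mathcal N$ is filtered by modules from ${}^\perp\mathcal N$ of
cardinality $\le\kappa$.
\end{lemma}
\begin{proof}
For each $N\in\mathcal N$, Theorem \ref{diamond} and the Hill Lemma give a
family $\mathcal H_N$ of submodules of $M$. Let $\mathcal H$ be the
intersection of these families. It contains $0$ and is closed under unions of
chains.

Let $H\in\mathcal H$ and $x\in M$, and put $G_0=H+xR$. Given $G_n$ with
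$|G_n/H|\le\kappa$, use (c) to find $G_{n,N}\in\mathcal H_N$ containing $G_n$
with $|G_{n,N}/H|\le\kappa$, and let $G_{n+1}=\sum_{N\in\mathcal N}G_{n,N}$.
The module $H'=\bigcup_nG_n$ equals $\bigcup_nG_{n,N}$ for each $N$. So
$H'\in\mathcal H$, $x\in H'$, and $|H'/H|\le\kappa$. By (b) and Lemma \ref{et},
$H'/H\in{}^\perp\mathcal N$. The filtration is now obtained by transfinite
induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strength}(1)]
Let $(\mathcal A,\mathcal B)$ be a cotorsion pair. For an infinite cardinal
$\kappa$, let $\mathcal A_\kappa={}^\perp\{N\in\mathcal B\mid|N|<\kappa\}$.
This class contains $\mathcal A$, and it is closed under submodules because $R$
is hereditary. Let $C$ be the class of all strong limit cardinals
$\kappa>|R|+\aleph_0$ such that each module in $\mathcal A_\kappa$ of
cardinality $<\kappa$ belongs to $\mathcal A$. There is only a set of
isomorphism types of modules of each cardinality, so $C$ is closed and
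unbounded.

Suppose that for each $\kappa\in C$ there is a module
$M_\kappa\in\mathcal A_\kappa\setminus\mathcal A$ of cardinality $\le\kappa$.
Then $|M_\kappa|=\kappa$, and we can take $\kappa$ as its underlying set. Using
G\"odel's pairing function and a fixed enumeration of $R$, code the addition
and the scalar multiplication of $M_\kappa$ by a subset of $\kappa$. Since
$\Ord$ is subtle, there are $\kappa<\lambda$ in $C$ such that $M_\kappa$ is a
submodule of $M_\lambda$. Then $M_\kappa\in\mathcal A_\lambda$ and
$|M_\kappa|<\lambda$, so $M_\kappa\in\mathcal A$, a contradiction.

So there is $\kappa\in C$ such that all modules in $\mathcal A_\kappa$ of
cardinality $\le\kappa$ belong to $\mathcal A$. Up to isomorphism, there are at
most $\kappa$ modules of cardinality $<\kappa$, so Lemma \ref{intersect}
applies to $\mathcal A_\kappa$. Hence each module in $\mathcal A$ is filtered
by modules from $\mathcal A$ of cardinality $\le\kappa$. By Lemma \ref{et}, a
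representative set of the latter modules generates
$(\mathcal A,\mathcal B)$.
\end{proof}

\section{Incomplete cotorsion pairs of abelian groups}
We first turn the failure of subtlety into a single combinatorial object.

\begin{definition} Let $\theta$ be an ordinal or $\Ord$. An \emph{incoherent
$\theta$--list} is a sequence of maps $a_\beta:\beta\to\omega$
($0<\beta<\theta$) such that $a_\gamma\ne a_\beta\rest\gamma$ whenever
$0<\gamma<\beta<\theta$.
\end{definition}

The next lemma is a class version of an argument of Friedman \cite{F}.

\begin{lemma}\label{list} If neither $\Ord$ nor any cardinal is subtle, then
there exists an incoherent $\Ord$--list.
\end{lemma}
\begin{proof}
We construct an incoherent $\theta$--list by induction on the ordinal $\theta$,
and finally for $\theta=\Ord$. For $\theta\le\omega$, let $a_\beta$ be constant
with value $\beta$.

For $\theta>\omega$, there are a closed cofinal $C\subseteq\theta$ containing
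$0$, and maps $b_\beta:\beta\to\{0,1\}$ ($0<\beta\in C$), such that
$b_\gamma\ne b_\beta\rest\gamma$ for all $0<\gamma<\beta$ in $C$. Indeed, if
$\theta=\eta+1$, take $C=\{0,\eta\}$. If $\theta$ is a limit ordinal of
cofinality $\rho<\theta$, take an increasing continuous cofinal sequence
$(\theta_i\mid i<\rho)$ with $\theta_0\ge\rho$. Let $C$ consist of $0$ and the
$\theta_i$, and let $b_{\theta_i}$ be the characteristic function of $\{i\}$.
In the remaining case, use that $\theta$ is not subtle.

For $\beta<\theta$ outside $C$, let $\beta^-<\beta<\beta^*$ be the two
neighbouring elements of $C$. Let $c_\beta$ be the $\beta$th term of the
incoherent $\beta^*$--list already chosen, and $\chi_\beta$ be the
characteristic function of $\{\beta^-\}$. Identifying $\omega^3$ with $\omega$,
we define
$$a_\beta(\xi)=(0,b_\beta(\xi),0)\ \text{ if }\beta\in C,\qquad
a_\beta(\xi)=(1,c_\beta(\xi),\chi_\beta(\xi))\ \text{ if }\beta\notin C.$$
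Suppose that $0<\gamma<\beta$ and $a_\gamma=a_\beta\rest\gamma$. The first two
coordinates show that $\gamma,\beta\notin C$. The third one gives
$\gamma^-=\beta^-$, so $\gamma^*=\beta^*$. But then
$c_\gamma\ne c_\beta\rest\gamma$, a contradiction.
\end{proof}

From now on, we fix an incoherent $\Ord$--list $(a_\beta)$. All groups are
abelian, and $\Ext$ stands for $\Ext^1_\Z$. Recall that $\Ext(-,N)$ takes
monomorphisms to epimorphisms.

Consider the subgroups of $\Q$
$$P=\sum_{p\text{ prime}}\tfrac1p\Z\qquad\text{and}\qquad
P'=P+\Z[\tfrac12].$$
Then $\Hom(P,\Z)=0=\Hom(P',P)$. Since $P/\Z\cong\bigoplus_p\Z/p\Z$, each group
$L$ gives an exact sequence
\begin{equation}\label{extP}
L\to\prod_pL/pL\to\Ext(P,L)\to0.
\end{equation}
In particular, $\Ext(P,P)$ has infinite torsion--free rank. The kernel of
$\Ext(P,P)\to\Ext(P,P')$ is a quotient of $\Hom(P,P'/P)$. This group is
torsion: it embeds into $\Hom(\frac12\Z,P'/P)$, because $P'/P$ is a $2$--group
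and all elements of $P/\frac12\Z$ have odd order. So we can fix elements
$\varepsilon_n\in\Ext(P,P)$, $n<\omega$, whose images in $\Ext(P,P')$ are
linearly independent over $\Z$.

By induction on $\beta$, we define torsion--free groups
$P\subseteq R_\beta\subseteq S_\beta$. Let $S_0=R_0=P'$. For $\beta>0$, let
$R_\beta=P$, and let $S_\beta$ be given by an extension
$$e_\beta:\qquad 0\to R_\beta\to S_\beta\to\bigoplus_{\xi<\beta}S_\xi\to0$$
whose restriction to the copy $P_\xi$ of $P$ in the summand $S_\xi$ is
$\varepsilon_{a_\beta(\xi)}$, for each $\xi<\beta$. Such an extension exists,
because each $\Ext(S_\xi,P)\to\Ext(P,P)$ is onto. For $\beta=0$, we let $e_0$
be the same sequence with the last term zero. Notice that
$|S_\beta|\le|\beta|+\aleph_0$.

We call an endomorphism \emph{scalar} if some non--zero multiple of it is the
multiplication by an integer.

\begin{lemma}\label{rigid} Let $\varphi:S_\gamma\to S_\beta$ be a homomorphism.
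\begin{enumerate}
\item If $\gamma>\beta$, then $\varphi(P)=0$.
\item If $\gamma<\beta$, then $\varphi=0$.
\item If $\gamma=\beta$, then $\varphi$ is scalar.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the triples $(\max(\gamma,\beta),\beta,\gamma)$, ordered
lexicographically. All the groups are torsion--free, so we are free to replace
$\varphi$ by a non--zero multiple.

First we show that $\varphi(R_\gamma)\subseteq R_\beta$. For $\xi<\beta$, let
$\varphi_\xi:S_\gamma\to S_\xi$ be the $\xi$th component of the induced map to
$S_\beta/R_\beta$. By the inductive premise, $\varphi_\xi(P)=0$ for
$\xi\ne\gamma$. If $\gamma<\beta$, we can also assume that $\varphi_\gamma$ is
the multiplication by an integer $n$. Then $n$ times the inclusion
$P_\gamma\subseteq\bigoplus_{\xi<\beta}S_\xi$ lifts to $S_\beta$. So
$n\varepsilon_{a_\beta(\gamma)}=0$, and $n=0$. In all cases,
$\varphi(P)\subseteq R_\beta$. Since $R_\gamma/P$ is torsion, our claim
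follows.

We can therefore assume that $\varphi$ acts on $R_\gamma$ as the multiplication
by an integer $m$. Next we show that $m=0$ when $\gamma\ne\beta$. If
$\gamma=0$, this holds because $\Hom(P',P)=0$. Let $\gamma>0$, and let
$\bar\varphi:\bigoplus_{\xi<\gamma}S_\xi\to\bigoplus_{\xi<\beta}S_\xi$ be
induced by $\varphi$. The pullback of $e_\beta$ along $\bar\varphi$ equals the
pushout of $e_\gamma$ along $m:P\to R_\beta$. We restrict this equality to a
suitable $P_\xi$, and read it in $\Ext(P,P')$.

If $\gamma>\beta$, take $\xi=\beta$. By the inductive premise,
$\bar\varphi(P_\beta)=0$. So $m\varepsilon_{a_\gamma(\beta)}=0$, and $m=0$.

If $\gamma<\beta$, take $\xi<\gamma$ with $a_\gamma(\xi)\ne a_\beta(\xi)$. By
the inductive premise, all components of $\bar\varphi\rest P_\xi$ vanish except
possibly the $\xi$th one, and we can assume that this one is the multiplication
by an integer $n$. Then
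$m\varepsilon_{a_\gamma(\xi)}=n\varepsilon_{a_\beta(\xi)}$, and again $m=0$.

This proves (1). In case (2) let $\psi=\varphi$, and in case (3) let
$\psi=\varphi-m$. Then $\psi$ factors through $\bigoplus_{\xi<\gamma}S_\xi$. By
the inductive premise, $\Hom(S_\xi,S_\beta)=0$ for all $\xi<\gamma$, so
$\psi=0$.
\end{proof}

For each ordinal $\alpha$, let $\mathcal F_\alpha$ be the class of all
torsion--free groups $X$ such that $\Hom(S_\xi,X)=0$ for all $\xi<\alpha$. This
class is closed under subgroups, and $S_\alpha\in\mathcal F_\alpha$ by Lemma
\ref{rigid}. The definition of $S_\alpha$ also gives:
\begin{equation}\label{root}
\text{if }X\in\mathcal F_\alpha,\ \varphi:S_\alpha\to X
\text{ and }\varphi(1)=0,\text{ then }\varphi=0.
\end{equation}
Indeed, $\varphi$ vanishes on $R_\alpha$ since $X$ is torsion--free, so it
factors through $\bigoplus_{\xi<\alpha}S_\xi$.

\begin{lemma}\label{closed} For each $\alpha$, the class $\mathcal F_\alpha$ is
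closed under transfinite extensions, and contains all torsion--free groups $X$
with $\Hom(P,X)=0$.
\end{lemma}
\begin{proof}
The second claim follows from \eqref{root} by induction on $\alpha$. The first
one is also proved by induction, and it is clear for $\alpha=0$ and at limit
steps. Let $(X_i\mid i\le\sigma)$ be an $\mathcal F_{\alpha+1}$--filtration of
$X$, and $\varphi:S_\alpha\to X$. Take the least $i$ with $\varphi(1)\in X_i$.
By the inductive premise, $X/X_i\in\mathcal F_\alpha$, so
$\varphi(S_\alpha)\subseteq X_i$ by \eqref{root}. The ordinal $i$ is not a
limit. It is not of the form $k+1$ either, since
$\Hom(S_\alpha,X_{k+1}/X_k)=0$. So $i=0$ and $\varphi=0$.
\end{proof}

Let $\mathcal S_\alpha$ be a representative set of the groups in
$\mathcal F_\alpha$ of cardinality $\le\beth_{\alpha+\omega+1}$, and let
$\mathcal D_\alpha={}^\perp(\mathcal S_\alpha^\perp)$. Since
$\Z\in\mathcal F_\alpha$, Lemmas \ref{et} and \ref{closed} give
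$\mathcal D_\alpha\subseteq\mathcal F_\alpha$. The class
$$\mathcal A=\bigcap_{\alpha\in\Ord}\mathcal D_\alpha
={}^\perp\Big(\bigcup_{\alpha\in\Ord}\mathcal S_\alpha^\perp\Big)$$
is the left--hand class of a cotorsion pair, and $\Hom(S_\beta,X)=0$ for all
$X\in\mathcal A$ and all $\beta$. Nevertheless, $\mathcal A$ contains groups
that are very close to direct sums of copies of $S_\beta$:

\begin{lemma}\label{big} Let $\beta$ be an ordinal and
$\lambda=\beth_{\beta+\omega}$. Then there is an exact sequence
$$0\to\Z^{(\lambda)}\to G\to S_\beta^{(2^\lambda)}\to0$$
with $G\in\mathcal A$.
\end{lemma}
\begin{proof}
First we show, by induction on $\beta$, that $S_\beta\in\mathcal D_\alpha$ for
all $\alpha\le\beta$. Let $S\subseteq S_\beta$ be the preimage of
$\bigoplus_{\xi<\alpha}S_\xi$. Then $S\in\mathcal F_\alpha$ and
$|S|\le|\alpha|+\aleph_0$, so $S\in\mathcal D_\alpha$. The factor
$S_\beta/S\cong\bigoplus_{\alpha\le\xi<\beta}S_\xi$ is in $\mathcal D_\alpha$
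by the inductive premise. Hence so is $S_\beta$.

Let $L=\Z^{(\lambda)}$. As $\lambda$ is a strong limit cardinal of countable
cofinality, $\lambda^{\aleph_0}=2^\lambda$. So $\prod_pL/pL$ has cardinality
$2^\lambda$, while its torsion subgroup has cardinality $\lambda$. By
\eqref{extP}, there are linearly independent elements $c_i\in\Ext(P,L)$,
$i<2^\lambda$. Lift them to $\Ext(\Q,L)$. These lifts define a class
$c\in\Ext(W,L)$, where $W=\Q^{(2^\lambda)}$.

Let $\psi:P\to W$ be non--zero. After replacing $\psi$ by a non--zero multiple,
we can assume that $\psi(1)$ has integer coordinates $n_i$. The pullback of $c$
along $\psi$ is then $\sum_in_ic_i\ne0$. So no non--zero map $P\to W$ lifts to
the middle term $G'$ of $c$. Since $\Hom(P,L)=0$, we get $\Hom(P,G')=0$.

Now embed $S_\beta^{(2^\lambda)}$ into $W$, and let $G$ be its preimage in
$G'$. For $\alpha\le\beta$, we have $G\in\mathcal D_\alpha$ by the first
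paragraph. For $\alpha>\beta$, we have $G\in\mathcal F_\alpha$ by Lemma
\ref{closed}, and $|G|=2^\lambda\le\beth_{\alpha+\omega+1}$. So
$G\in\mathcal D_\alpha$ in this case as well.
\end{proof}

The final step is Hunter's counting argument, in the form used for precovers by
\v Saroch \cite{Sa} (see also \cite{BS}).

\begin{theorem}\label{noprecover} The group $\Q$ has no
$\mathcal A$--precover. In particular, the cotorsion pair
$(\mathcal A,\mathcal A^\perp)$ is not complete.
\end{theorem}
\begin{proof}
Suppose that $f:X\to\Q$ is an $\mathcal A$--precover, with kernel $K$. Since
$\Z\in\mathcal A$, the map $f$ is onto, so it defines a class
$e\in\Ext(\Q,K)$. Take $\beta$ such that $\lambda=\beth_{\beta+\omega}\ge|K|$,
and a non--zero map $\tau:S_\beta\to\Q$. As $\Hom(S_\beta,X)=0$, the pullback
of $e$ along $\tau$ is non--zero.

For $J\subseteq2^\lambda$, let $\tau_J:S_\beta^{(2^\lambda)}\to\Q$ be equal to
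$\tau$ on the summands indexed by $J$, and zero on the others. The pullbacks of
$e$ along the maps $\tau_J$ are $2^{2^\lambda}$ distinct elements of
$\Ext(S_\beta^{(2^\lambda)},K)$. Let $G\in\mathcal A$ be as in Lemma \ref{big}.
Each map $G\to\Q$ factors through $f$, so all these elements become zero in
$\Ext(G,K)$. Hence they lie in the image of $\Hom(\Z^{(\lambda)},K)$. But the
latter group has cardinality at most $2^\lambda$, a contradiction.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{strength}]
Part (1) was proved in Section 4. Part (2) follows from Lemma \ref{list} and
Theorem \ref{noprecover}.

Consider a model of GBC in which $\Ord$ is subtle. Its constructible universe,
together with the classes definable over it, is a model of GBC and V = L. All
these classes belong to the original model, so $\Ord$ is still subtle. By (1),
all cotorsion pairs of abelian groups are complete in the new model.

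Conversely, consider a model in which all such pairs are complete. By (2),
either $\Ord$ is subtle in it, or it contains a subtle cardinal $\kappa$. In
the latter case, $(V_\kappa,V_{\kappa+1})$ is a model of GBC in which $\Ord$ is
subtle.
\end{proof}

\end{document}
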